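\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\title{Complex hyperbolic lattices and proper affine actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\lie}{\mathfrak}
\newcommand{\Sch}{\mathcal{S}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cors}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
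\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\maketitle

\begin{abstract}
Let $\G$ be a cocompact arithmetic lattice of simplest type in $\SU(n,1)$, with $n\geq2$. We show that $\G$ acts properly discontinuously by affine transformations on a finite dimensional vector space. It follows that a non compact simple Lie group with finite center has a lattice admitting such an action exactly when it does not have property (T). The actions are built from harmonic forms and their Hecke translates, and their properness is read from a potential over the geodesic flow.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider a discrete group $\G$. We say that $\G$ \emph{acts properly on an affine space} if it has a properly discontinuous action by affine transformations on a finite dimensional real vector space. For a torsion free group this means being the fundamental group of a complete flat affine manifold.

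The problem of describing these groups goes back to Milnor~\cite{milnor}, who showed that torsion free virtually polycyclic groups occur and asked if there are others. Margulis~\cite{margulis} found proper actions of non abelian free groups on $\R^3$. The widest class of examples comes from the following theorem.

\begin{thm}[Danciger--Gu\'eritaud--Kassel~\cite{dgk}]\label{thm:dgk}
Every finitely generated right-angled Coxeter group acts properly on an affine space.
\end{thm}

The property passes to subgroups and to finite index overgroups. By the work of Haglund--Wise~\cite{hw}, Agol~\cite{agol} and Bergeron--Haglund--Wise~\cite{bhw}, it is then shared by all cubulated hyperbolic groups, among which are cocompact lattices of $\SO(n,1)$ for every $n$.

For lattices in most of the other simple Lie groups, every affine action has a fixed point:

\begin{thm}[Margulis~\cite{margulisbook} in higher rank, Starkov~\cite{starkov} in general]\label{thm:starkov}
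Let $\G$ be a lattice in a connected non compact simple Lie group with finite center, not locally isomorphic to $\SO(n,1)$ or $\SU(n,1)$. Then $H^1(\G,E)=0$ for every finite dimensional real representation $E$ of $\G$.
\end{thm}

This leaves the groups $\SU(n,1)$ with $n\geq2$. To our knowledge, none of their lattices was known to act properly on an affine space. Theorem~\ref{thm:dgk} cannot be applied, since Py~\cite{py} has shown that a cocompact lattice of $\SU(n,1)$ embeds in no Coxeter group. The purpose of this work is to settle this remaining case.

\begin{defi}\label{defi:simplest}
Let $\K_0$ be a totally real number field, $\K$ a totally imaginary quadratic extension of $\K_0$, and $H$ a Hermitian form on $\K^{n+1}$ that has signature $(n,1)$ at one archimedean place and is definite at the others. A lattice of $\SU(n,1)$ is \emph{arithmetic of simplest type} if it is commensurable, up to conjugation, with such a group $\SU(H,\mathcal O_\K)$. It is cocompact when $\K_0\neq\Q$.
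\end{defi}

\begin{thmA}[Corollary \ref{cor:complex}]
Let $n\geq2$. Every cocompact arithmetic lattice of simplest type in $\SU(n,1)$ acts properly on an affine space.
\end{thmA}

Thus, in every dimension, there are closed complex hyperbolic manifolds that are homotopy equivalent to complete flat affine manifolds. One also obtains a classification.

\begin{cors}[Corollary \ref{cor:classification}]
A connected non compact simple Lie group with finite center has a lattice acting properly on an affine space if and only if it is locally isomorphic to $\SO(n,1)$ or to $\SU(n,1)$, that is, if and only if it does not have Kazhdan's property (T).
\end{cors}

The method uses no totally geodesic hypersurfaces. It therefore also applies to the real hyperbolic lattices defined by skew-Hermitian forms over quaternion algebras, which as far as we know have not been cubulated in dimension $n\geq5$.

\begin{cors}[Corollary \ref{cor:real}]
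Let $n\geq4$ and $n\neq7$. Every cocompact arithmetic lattice of $\SO_0(n,1)$ acts properly on an affine space.
\end{cors}

These statements follow from a cohomological criterion. By a \emph{$G$-module} we mean a finite dimensional real representation of the Lie group $G$. A representation of a subgroup of $G$ is an \emph{iterated extension of $G$-modules} if it has an invariant filtration whose successive quotients are restrictions of $G$-modules.

\begin{thmB}[Theorem \ref{thm:positive} and Proposition \ref{prop:converse}]
Let $\G$ be a cocompact arithmetic lattice in a connected linear simple Lie group $G$ of real rank one. The following are equivalent:
\begin{itemize}
\item[i)] $H^1(\G',E)\neq0$ for some finite index subgroup $\G'$ and some non trivial irreducible $G$-module $E$;
\item[ii)] some finite index subgroup of $\G$ has a proper affine action whose linear part is an iterated extension of $G$-modules.
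\end{itemize}
When they hold, $\G$ itself acts properly on an affine space.
\end{thmB}

Let us explain the proof. In Sambarino's study~\cite{sambarino} of hyperconvex representations, which builds on Ledrappier~\cite{ledrappier}, the Jordan projections of a representation are the periods of one function over the geodesic flow. The averages of this function span the limit cone, and estimates that are uniform over the group become the positivity of a potential. A similar picture holds for affine actions. There the periods are Margulis invariants, and the corresponding potential was introduced for surface groups by Labourie~\cite{labourie} and Goldman--Labourie--Margulis~\cite{glm}.

Labourie's potential is linear in a closed 1-form $\alpha$. On a closed surface its mean is zero, and this prevents properness. We let $\G$ act instead on a two step nilpotent group $W\times\lie g$, where $W$ is a $G$-module. Such an action is given by 1-forms $\alpha$ and $\eta$, with values in $W$ and in $\lie g$, that satisfy
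$$d\alpha=0,\qquad d\eta=-\kappa_\alpha,$$
where $\kappa_\alpha$ is a 2-form depending quadratically on $\alpha$. In \S\ref{sec:potential} we attach to $(\alpha,\eta)$ a potential $F$ and show that the action is proper if $F>0$.

Two difficulties appear. The class of $\kappa_\alpha$ in $H^2(\G,\lie g)$ obstructs the existence of $\eta$, and $F$ has no evident sign. Both are removed by replacing $\alpha$ with a weighted direct sum of its translates under the commensurator of $\G$. In \S\ref{sec:hecke} we choose the weights, allowing small negative ones, so that the obstruction vanishes and $F$ is uniformly close to a constant. This constant is computed in \S\ref{sec:harmonic}, and it is positive when $\alpha$ is harmonic.

These steps have precedents. For surfaces and the adjoint representation, the positivity in \S\ref{sec:harmonic} is an averaged form of Wolf's formula~\cite{wolf} for the Hessian of geodesic length. A uniformly positive second variation was recently used by Yao--Zhang~\cite{yz} to construct Anosov representations of surface groups. Averaging products of Hecke translates to obtain invariant forms is a technique of Venkataramana~\cite{venky}, and Stover--Toledo~\cite{st} used cup products to build two step nilpotent quotients of central extensions of the lattices in Theorem A.

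In the last section we check condition i) with theta series. This goes back to Kazhdan~\cite{kazhdan}, Borel--Wallach~\cite{bw} and Li~\cite{li}. We include a proof in order to have the exact statement we need.

We obtain no bound on the dimension of the affine space, and we do not treat non uniform or non arithmetic lattices.

\section{Affine actions and potentials}\label{sec:potential}

Let $G$ be a connected linear simple Lie group of real rank one, $K$ a maximal compact subgroup, $\lie g=\lie k\oplus\lie p$ the Cartan decomposition and $B$ the Killing form. Let $\X=G/K$, with base point $o$. Fix a $B$-orthonormal basis $X_1,\dots,X_m$ of $\lie p$ and a unit vector $h\in\lie p$, and put $a_t=\exp(th)$. The group $K$ is transitive on the unit sphere of $\lie p$, and $G=K\{a_t:t\geq0\}K$.

Let $\G$ be a torsion free cocompact lattice of $G$. If $M$ is the centralizer of $h$ in $K$, then right multiplication by $a_t$ on $\G\backslash G/M$ is the geodesic flow of $\G\backslash\X$.

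Suppose that a function $f$ on $G$ is left invariant under a cocompact lattice. We write $\int f$ for its mean over the quotient and $\|f\|_2$ for the corresponding $L^2$ norm. Both are unchanged if the lattice is replaced by a finite index subgroup. We write $D_X$ for the derivative along the left invariant field $X\in\lie g$, so that $\int D_Xf=0$.

\subsubsection*{Equivariant forms}

Let $E$ be a $G$-module. Denote by $\Omega^p(\G,E)$ the space of smooth $E$-valued $p$-forms $\alpha$ on $\X$ such that $\g^*\alpha=\g\alpha$ for all $\g\in\G$. The cohomology of this complex is $H^p(\G,E)$, which is finite dimensional.

We read forms in the moving frame: for $g\in G$ and $Y_1,\dots,Y_p\in\lie p=T_o\X$ set
$$\alpha_g(Y_1,\dots,Y_p)=g^{-1}\alpha(g_*Y_1,\dots,g_*Y_p).$$
This identifies $\Omega^p(\G,E)$ with the smooth $K$-equivariant functions from $\G\backslash G$ to $\Hom(\Lambda^p\lie p,E)$. In degrees $0$ and $1$ the differential becomes
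\begin{equation}\label{eq:d}
\begin{aligned}
ds(X)&=D_Xs+Xs,\\
d\alpha(X,Y)&=D_X\alpha(Y)-D_Y\alpha(X)+X\alpha(Y)-Y\alpha(X),
\end{aligned}
\end{equation}
and similarly in higher degrees.

A form is \emph{homogeneous} if it is constant as a function on $\G\backslash G$. The mean $\int\alpha$ of a form is a homogeneous form, and $d\int\alpha=\int d\alpha$.

We will need two standard facts. The first is Hodge theory on $\G\backslash\X$. The second is the vanishing of the relative Lie algebra cohomology $H^2(\lie g,\lie k;\lie g)$.

\begin{prop}[see Borel--Wallach~{\cite[Ch.~II and VII]{bw}}]\label{prop:standard}\
\begin{itemize}
\item[i)] For the $C^\infty$ topology, the cohomology class of a closed form depends continuously on the form, and $d$ has a continuous linear right inverse on the space of exact forms.
\item[ii)] Every closed homogeneous 2-form with values in $\lie g$ is the differential of a homogeneous 1-form.
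\end{itemize}
\end{prop}

\subsubsection*{Two step nilpotent groups}

An \emph{orthogonal module} is a $G$-module $W$ with an invariant non degenerate symmetric bilinear form $\langle\,,\rangle$, of any signature. Define $\beta:W\times W\to\lie g$ by
\begin{equation}\label{eq:beta}
B(\beta(v,w),X)=\langle Xv,w\rangle\qquad\text{for all }X\in\lie g.
\end{equation}
This map is skew symmetric and $G$-equivariant. Let $N$ be the vector space $W\oplus\lie g$ with the group law
$$(v,Y)(w,Z)=\big(v+w,\;Y+Z+\tfrac12\beta(v,w)\big).$$
The group $G$ acts on $N$ by linear automorphisms, and left translations of $N$ are affine maps. Hence $N\rtimes G$ acts on $N$ by affine transformations. The linear part of this action is an extension of $W$ by $\lie g$.

For a closed form $\alpha\in\Omega^1(\G,W)$, define the closed form $\kappa_\alpha\in\Omega^2(\G,\lie g)$ by
$$\kappa_\alpha(X,Y)=\beta(\alpha(X),\alpha(Y)).$$

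\begin{defi}
A \emph{flat pair} for $\G$ consists of $\alpha\in\Omega^1(\G,W)$ and $\eta\in\Omega^1(\G,\lie g)$ such that $d\alpha=0$ and $d\eta=-\kappa_\alpha$.
\end{defi}

\begin{lemma}\label{lemma:holonomy}
Given a flat pair, there are a smooth map $\Phi:\X\to N$ with $\Phi^{-1}d\Phi=(\alpha,\eta)$ and a morphism $\rho:\G\to N\rtimes G$, lifting the inclusion $\G\subset G$, such that $\Phi(\g x)=\rho(\g)\Phi(x)$.
\end{lemma}

\begin{proof}
The Lie bracket of $N$ is $[(v,Y),(w,Z)]=(0,\beta(v,w))$. The equations of a flat pair are thus the Maurer--Cartan equation for the form $(\alpha,\eta)$, and $\Phi$ exists because $\X$ is simply connected.

The maps $x\mapsto\Phi(\g x)$ and $x\mapsto\g\Phi(x)$ have the same logarithmic derivative, so they differ by a left translation. Hence there is a unique $\rho(\g)$ above $\g$ with the required property. Uniqueness implies that $\rho$ is a morphism.
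\end{proof}

\subsubsection*{The potential of a flat pair}

The element $h$ is diagonalizable on $W$ with real eigenvalues. Given a closed form $\alpha\in\Omega^1(\G,W)$, consider the function $b=\alpha(h):\G\backslash G\to W$, and let $b^\mu$ be its component in the $\mu$-eigenspace of $h$. Put
$$y(g)=\sum_{\mu<0}\int_0^\infty e^{\mu s}b^\mu(ga_s)\,ds-\sum_{\mu>0}\int_{-\infty}^0e^{\mu s}b^\mu(ga_s)\,ds.$$
The function $y:\G\backslash G\to W$ is continuous and $C^1$ along the flow. With a dot for the derivative along the flow, it satisfies
\begin{equation}\label{eq:y}
\dot y+hy=b^0-b.
\end{equation}
We set $P_\alpha=\tfrac12\langle hb,y\rangle$.

\begin{defi}
The \emph{potential} of a flat pair $(\alpha,\eta)$ is the continuous function on $\G\backslash G$ given by
$$F=B(\eta(h),h)+P_\alpha.$$
\end{defi}

Let $\chi:N\to\R$ be the linear form $\chi(w,Z)=B(Z,h)$. The next proposition says that, in a suitable equivariant frame, the holonomy along a geodesic shifts $\chi$ by the integral of $F$.

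\begin{prop}\label{prop:shift}
There is a continuous map $\Psi:G\to N\rtimes G$ such that $\Psi(\g g)=\rho(\g)\Psi(g)$ and
$$\chi\big(\Psi(g)^{-1}\Psi(ga_t)\,p\big)=\chi(p)+\int_0^tF(ga_s)\,ds$$
for all $\g\in\G$, $g\in G$, $t\in\R$ and $p\in N$.
\end{prop}

\begin{proof}
Define $\Psi(g)=\Phi(go)\cdot g\cdot(y(g),0)$, the product being taken in $N\rtimes G$. It is equivariant by Lemma~\ref{lemma:holonomy}. For fixed $g$ one has $\Psi(g)^{-1}\Psi(ga_t)=n_t\cdot a_t$, where
$$n_t=(-y(g),0)\cdot g^{-1}\big(\Phi(go)^{-1}\Phi(ga_to)\big)\cdot(a_ty(ga_t),0)\in N.$$
The middle factor has logarithmic derivative $a_t(b,\eta(h))$. Here and below, functions are evaluated at $ga_t$.

If a curve $c_t$ in $N$ has logarithmic derivative $(u,Z)$, then the curve $c_t\cdot(v_t,0)$ has logarithmic derivative
$$\big(u+\dot v,\;Z+\beta(u,v)+\tfrac12\beta(\dot v,v)\big).$$
We apply this to $v_t=a_ty$, for which $\dot v_t=a_t(b^0-b)$ by (\ref{eq:y}), and obtain
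\begin{equation}\label{eq:logder}
n_t^{-1}\dot n_t=a_t\big(b^0,\;\eta(h)+\tfrac12\beta(b+b^0,y)\big).
\end{equation}

Write $n_t=(w_t,Y_t)$, so that $n_0=(0,0)$ and
$$n_t^{-1}\dot n_t=\big(\dot w_t,\;\dot Y_t-\tfrac12\beta(w_t,\dot w_t)\big).$$
The first component of (\ref{eq:logder}) shows that $w_t\in\ker h$ for all $t$. By (\ref{eq:beta}),
\begin{equation}\label{eq:kernel}
B(\beta(w,v),h)=0\qquad\text{for all }w\in\ker h\text{ and }v\in W.
\end{equation}
We now pair the second component of (\ref{eq:logder}) with $h$, which is fixed by $a_t$. This gives
$$B(\dot Y_t,h)=B(\eta(h),h)+\tfrac12\langle hb,y\rangle=F(ga_t).$$

Finally, for $p=(v,Z)$, the second component of $n_ta_t\,p$ is $Y_t+a_tZ+\tfrac12\beta(w_t,a_tv)$. Using (\ref{eq:kernel}) again we find $\chi(n_ta_t\,p)=B(Y_t,h)+\chi(p)$.
\end{proof}

\begin{rem}
The function $F$ is $M$-invariant, so it is a potential for the geodesic flow. The map $\Psi$ is right $M$-equivariant. If $\g g\in ga_\ell M$, the proposition shows that $\rho(\g)$ shifts the affine function $\chi\circ\Psi(g)^{-1}$ by the integral of $F$ over the closed geodesic of $\g$. The periods of $F$ are thus the Margulis invariants of $\rho$.
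\end{rem}

\begin{cor}\label{cor:proper}
If $F>0$, then $\rho$ is a proper affine action of $\G$ on $N$.
\end{cor}

\begin{proof}
Let $C\subset N$ be compact, and consider the compact set $C'=\bigcup_{k\in K}\Psi(k)^{-1}C$. Suppose that $p$ and $\rho(\g)p$ both belong to $C$. Write $\g k'=ka_t$ with $k,k'\in K$ and $t\geq0$.

Since $\rho(\g)\Psi(k')=\Psi(ka_t)$, the map $\Psi(k)^{-1}\Psi(ka_t)$ sends $\Psi(k')^{-1}p\in C'$ to $\Psi(k)^{-1}\rho(\g)p\in C'$. Proposition~\ref{prop:shift} gives
$$t\min F\leq2\max_{C'}|\chi|.$$
As $t=d(o,\g o)$, only finitely many $\g$ are possible.
\end{proof}

We will freely pass to finite index subgroups, by the following standard remark.

\begin{lemma}\label{lemma:induction}
If a finite index subgroup $\Delta'$ of a group $\Delta$ acts properly on an affine space, then so does $\Delta$.
\end{lemma}

\begin{proof}
Let $A$ be this space. The $\Delta'$-equivariant maps $\Delta\to A$ form a finite dimensional affine space, on which $\Delta$ acts by right translation of the variable. Evaluation at the identity is a continuous $\Delta'$-equivariant map to $A$. So the action of $\Delta'$ is proper, and hence that of $\Delta$.
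\end{proof}

\section{Harmonic forms}\label{sec:harmonic}

In this section we compute what the mean of the potential has to be when $\alpha$ is harmonic. We do not assume that $\kappa_\alpha$ is exact.

Every $G$-module $E$ has a $K$-invariant scalar product $(\,,)$ for which the elements of $\lie p$ are symmetric. We fix one and write $|\cdot|$ for its norm. The Hodge Laplacian is then the sum of a differential and an algebraic Laplacian, both non negative, and this has the following consequence.

\begin{thm}[Matsushima--Murakami~\cite{mm}]\label{thm:mm}
The harmonic representative $\sigma$ of a class in $H^1(\G,E)$ satisfies, for all $X,Y\in\lie p$,
$$D_X\sigma(Y)=D_Y\sigma(X),\qquad X\sigma(Y)=Y\sigma(X),\qquad\sum_iX_i\sigma(X_i)=0.$$
\end{thm}

\begin{prop}\label{prop:mean}
Let $E$ be a $G$-module without non zero invariant vectors, and assume $H^1(\G,E)\neq0$. Then there are an orthogonal module $W$, a closed form $\alpha\in\Omega^1(\G,W)$ and a homogeneous form $\bar\eta\in\Omega^1(\G,\lie g)$ such that
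$$d\bar\eta=-\int\kappa_\alpha,\qquad B(\bar\eta(h),h)>0,\qquad\int P_\alpha\geq0.$$
\end{prop}

\begin{proof}
Let $W=E\oplus E$, where $K$ acts diagonally and $X\in\lie p$ acts by $X(v,w)=(Xw,Xv)$. This is a $G$-module, since $(v,w)\mapsto(v+w,v-w)$ identifies it with $E\oplus E^*$. It has the invariant form
$$\langle(v,w),(v',w')\rangle=(v,v')-(w,w').$$

Let $\sigma\in\Omega^1(\G,E)$ be a non zero harmonic form, and define $\alpha=(\sigma,0)$ in the moving frame. Formula (\ref{eq:d}) and the first two identities of Theorem~\ref{thm:mm} show that $d\alpha=0$. The form $\int\kappa_\alpha$ is closed and homogeneous, so Proposition~\ref{prop:standard} provides a homogeneous $\bar\eta$ with $d\bar\eta=-\int\kappa_\alpha$.

Write $\sigma_i=\sigma(X_i)$. As $[X_i,X_j]\in\lie k$, formula (\ref{eq:beta}) and the last two identities of Theorem~\ref{thm:mm} give
\begin{align*}
\sum_{i,j}B\big(\kappa_\alpha(X_i,X_j),[X_i,X_j]\big)
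&=\sum_{i,j}\big([X_i,X_j]\sigma_i,\sigma_j\big)\\
&=\sum_{i,j}(X_j\sigma_i,X_i\sigma_j)-\Big|\sum_iX_i\sigma_i\Big|^2\\
&=\sum_{i,j}|X_i\sigma_j|^2.
\end{align*}
On the other hand $d\bar\eta(X,Y)=[X,\bar\eta(Y)]-[Y,\bar\eta(X)]$. Recall that $\sum_i(\ad X_i)^2$ acts on $\lie p$ as the scalar $1/2$. Hence
\begin{align*}
\sum_{i,j}B\big(d\bar\eta(X_i,X_j),[X_i,X_j]\big)
&=-2\sum_{i,j}B\big(\bar\eta(X_j),[X_i,[X_i,X_j]]\big)\\
&=-\sum_jB(\bar\eta(X_j),X_j)=-m\,B(\bar\eta(h),h).
\end{align*}
The last equality holds because $\bar\eta$ is $K$-equivariant and $K$ is transitive on the unit sphere of $\lie p$. Comparing the two computations,
$$B(\bar\eta(h),h)=\frac1m\int\sum_{i,j}|X_i\sigma_j|^2.$$
This number is positive: $\lie p$ generates $\lie g$, so no non zero vector of $E$ is killed by all the $X_i$.

It remains to treat $P_\alpha$. Write $y=(y_1,y_2)$, and let $v$ be the component of $\sigma(h)$ orthogonal to $\ker h$ in $E$. Equation (\ref{eq:y}) reads
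$$\dot y_1+hy_2=-v,\qquad\dot y_2+hy_1=0.$$
Since $hb=(0,hv)$, we get
$$2P_\alpha=-(hv,y_2)=(\dot y_1+hy_2,hy_2)=\frac d{dt}(y_1,hy_2)+|hy_1|^2+|hy_2|^2.$$
The flow preserves the measure of $\G\backslash G$, so the first term has mean zero. Thus $\int P_\alpha\geq0$.
\end{proof}

\section{The potential can be made positive}\label{sec:hecke}

Assume from now on that $\G$ is arithmetic. In this section we only use that its commensurator $\Lambda$ is dense in $G$ (see Margulis~\cite[Ch.~IX]{margulisbook}).

\subsubsection*{Hecke averages}

For a function $f$ on $\G\backslash G$ and $c\in\Lambda$, put $f^c(g)=f(cg)$. This function is invariant under the finite index subgroup $\G\cap c^{-1}\G c$, and it has the same mean and the same $L^2$ norm as $f$. If $\G c\G$ is the disjoint union of $\G c_1,\dots,\G c_k$, the Hecke operator
$$T_cf=\frac1k\sum_if^{c_i}$$
preserves $\G$-invariance. Let $\mathcal T$ be the convex hull of all finite products of the operators $T_c$.

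All these operations commute with right translations. Through the moving frame they therefore act on forms and commute with $d$.

\begin{lemma}\label{lemma:hecke}
Let $f_1$ be a smooth and $f_2$ a continuous function on $\G\backslash G$, with values in Euclidean spaces. There is a sequence $T_j\in\mathcal T$ such that $T_jf_1\to\int f_1$ in the $C^\infty$ topology and $T_jf_2\to\int f_2$ uniformly.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the closure of $\{(Tf_1,Tf_2):T\in\mathcal T\}$ in $C^\infty\times C^0$. The operators of $\mathcal T$ commute with right translations and do not increase the supremum norm, so $\mathcal C$ is compact by the Arzel\`a--Ascoli theorem. It is also convex and $\mathcal T$-invariant, and all its elements have the same mean.

Let $f$ be the unique element of $\mathcal C$ of least $L^2$ norm. For $c\in\Lambda$ one has $\|T_cf\|_2\leq\|f\|_2$, hence $T_cf=f$. So, on a finite cover of $\G\backslash G$, the function $f$ is the average of the functions $f^{c_i}$, which have the same norm as $f$. By strict convexity they all equal $f$. Then $f$ is invariant under the dense subgroup $\Lambda$, and it is constant.
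\end{proof}

The next lemma says that linear combinations of translates can be realized by enlarging the module.

\begin{lemma}\label{lemma:sum}
Let $\alpha\in\Omega^1(\G,W)$ be closed, and let $S$ be a real linear combination of elements of $\mathcal T$. There are a finite index subgroup $\G'$, an orthogonal module $W'$ and a closed form $\alpha'\in\Omega^1(\G',W')$ such that
$$\kappa_{\alpha'}=S\kappa_\alpha\qquad\text{and}\qquad P_{\alpha'}=SP_\alpha.$$
\end{lemma}

\begin{proof}
Write $Sf=\sum_{i=1}^kt_if^{c_i}$, with $c_i\in\Lambda$ and non zero real numbers $t_i$. Take $W'=W^k$, with the form $t_i\langle\,,\rangle$ on the $i$-th summand, and put
$$\G'=\G\cap\bigcap_ic_i^{-1}\G c_i,\qquad\alpha'=(\alpha^{c_1},\dots,\alpha^{c_k}).$$
By (\ref{eq:beta}), the bracket of $W'$ is $\beta'(v,w)=\sum_it_i\beta(v_i,w_i)$. The function $y$ associated to $\alpha'$ is $(y^{c_1},\dots,y^{c_k})$. Both formulas follow.
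\end{proof}

\subsubsection*{Proof of Theorem B}

\begin{thm}\label{thm:positive}
Let $E$ be a $G$-module without non zero invariant vectors, and assume $H^1(\G,E)\neq0$. Then some finite index subgroup of $\G$ has a flat pair with positive potential. In particular $\G$ acts properly on an affine space.
\end{thm}

\begin{proof}
Take $\alpha$ and $\bar\eta$ from Proposition~\ref{prop:mean}, and write $\bar\kappa=\int\kappa_\alpha=-d\bar\eta$. By Lemma~\ref{lemma:hecke} there are $T_j\in\mathcal T$ such that $T_j\kappa_\alpha\to\bar\kappa$ in $C^\infty$ and $T_jP_\alpha\to\int P_\alpha$ uniformly.

We first remove the obstruction. The classes $[T\kappa_\alpha]$, for $T\in\mathcal T$, span a subspace of the finite dimensional space $H^2(\G,\lie g)$. Choose $R_1,\dots,R_q\in\mathcal T$ such that the classes $[R_l\kappa_\alpha]$ form a basis of this subspace, and write
$$[T_j\kappa_\alpha]=\sum_l\varepsilon_{j,l}\,[R_l\kappa_\alpha].$$
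Since $[T_j\kappa_\alpha]\to[\bar\kappa]=0$, every $\varepsilon_{j,l}$ tends to zero as $j\to\infty$. Put
$$S_j=T_j-\sum_l\varepsilon_{j,l}R_l.$$
Then $S_j\kappa_\alpha$ is exact in $\Omega^2(\G,\lie g)$. We still have $S_j\kappa_\alpha\to\bar\kappa$ in $C^\infty$ and $S_jP_\alpha\to\int P_\alpha$ uniformly.

The exact forms $\bar\kappa-S_j\kappa_\alpha$ tend to zero, so by Proposition~\ref{prop:standard} they have primitives tending to zero. Adding these primitives to $\bar\eta$, we obtain $\eta_j\in\Omega^1(\G,\lie g)$ with
$$d\eta_j=-S_j\kappa_\alpha\qquad\text{and}\qquad\eta_j\to\bar\eta.$$
Up to here everything takes place on the fixed compact manifold $\G\backslash G$.

Lemma~\ref{lemma:sum}, applied to $S_j$, now gives a finite index subgroup $\G_j$ and a form $\alpha_j$ such that $(\alpha_j,\eta_j)$ is a flat pair for $\G_j$. Its potential is
$$F_j=B(\eta_j(h),h)+S_jP_\alpha.$$
It converges uniformly on $G$ to the constant $B(\bar\eta(h),h)+\int P_\alpha$, which is positive by Proposition~\ref{prop:mean}. Hence $F_j>0$ for large $j$. The last statement follows from Corollary~\ref{cor:proper} and Lemma~\ref{lemma:induction}.
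\end{proof}

Every lattice of $G$ has a torsion free subgroup of finite index, and restriction to it is injective on $H^1$. So Theorem~\ref{thm:positive} gives the implication i)$\Rightarrow$ii) of Theorem B. The converse is elementary.

\begin{prop}\label{prop:converse}
Let $\Delta$ be a lattice of $G$ with a proper affine action whose linear part is an iterated extension of $G$-modules. Then $H^1(\Delta,E)\neq0$ for some non trivial irreducible $G$-module $E$.
\end{prop}

\begin{proof}
Realize the affine space as the hyperplane $\{\xi=1\}$ of a linear representation $L$ of $\Delta$, where $\xi$ is an invariant linear form. Then $L$ has a filtration whose quotients are irreducible $G$-modules.

Suppose that the conclusion fails. Whenever a trivial quotient lies immediately above a non trivial one, their extension splits and they can be exchanged. We thus find a submodule $L_0$ with only trivial quotients, such that $L/L_0$ has only non trivial ones.

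By Borel's density theorem $L/L_0$ has no non zero invariant linear form, so $\xi$ does not vanish identically on $L_0$. Then $\Delta$ acts properly, through a unipotent group, on the non empty set $L_0\cap\{\xi=1\}$. This is impossible, since $\Delta$ contains a non abelian free group.
\end{proof}

\section{Lattices of simplest type}

Fix $n\geq2$, and let $\K_0$, $\K$ and $H$ be as in Definition~\ref{defi:simplest}. The case $\K_0=\Q$ is allowed. Let $V=\C^{n+1}$ be the Hermitian space at the place of signature $(n,1)$, and let $e_0,\dots,e_n$ be an orthonormal basis of $V$ with $e_0$ negative.

In this section $G$ is either $\SU(n,1)$ or the identity component $\SO_0(n,1)$ of its subgroup of real matrices. We identify the unit ball of $\C^n$ with the set of negative lines by $z\mapsto\C(e_0+\sum_iz_ie_i)$. Then $\X$ is the ball or its set of real points, and $o=0$.

\begin{prop}[cf. Kazhdan~\cite{kazhdan}, Borel--Wallach~{\cite[Ch.~VIII]{bw}}, Li~\cite{li}]\label{prop:theta}
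Let $\G$ be a torsion free cocompact lattice of $G$ contained in $\SU(H,\mathcal O_\K)$. Then $H^1(\G',V^*)\neq0$ for some finite index subgroup $\G'$.
\end{prop}

The proof uses a closed form with values in the Weil representation, as in Kudla--Millson~\cite{km}, and a weak containment argument in the spirit of Burger--Sarnak~\cite{bs}.

\subsubsection*{The Weil representation}

We recall some classical facts, for which we refer to Folland~\cite{folland} and Lion--Vergne~\cite{lv}. Let $U(\lambda)$, for $\lambda\in\R^{2r}$, be the Weyl operators of the Schr\"odinger representation on $L^2(\R^r)$, and let $\Sch$ be the Schwartz space. The metaplectic group $\Mp(2r,\R)$ acts unitarily on $L^2(\R^r)$ and smoothly on $\Sch$, with $gU(\lambda)g^{-1}=U(g\lambda)$. The theta distributions
$$\Theta_\lambda(\phi)=\sum_{k\in\Z^r}(U(\lambda)\phi)(k),\qquad\phi\in\Sch,$$
have the following properties.
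\begin{itemize}
\item[a)] $|\Theta_\lambda(\phi)|$ is continuous in $(\lambda,\phi)$ and $\Z^{2r}$-periodic in $\lambda$, and
$$\int_{[0,1]^{2r}}|\Theta_\lambda(\phi)|^2\,d\lambda=\|\phi\|^2.$$
\item[b)] If $\lambda\in\Q^{2r}$, then $\Theta_\lambda$ is invariant under a finite index subgroup of the preimage of $\Sp(2r,\Z)$ in $\Mp(2r,\R)$.
\end{itemize}

The Fock model identifies $L^2(\R^r)$ with a space of entire functions of $r$ variables $\zeta_i$. The monomials are orthogonal, with $\|\zeta^k\|^2=k!$, and $\Sch$ consists of the functions whose homogeneous components have rapidly decreasing norms. The complexified derivative of $U$ acts by linear combinations of the $\zeta_i$ and the $\partial_{\zeta_i}$. The symplectic Lie algebra acts by symmetrized quadratic expressions in these operators.

Choose a non zero $\delta\in\K$ with $\bar\delta=-\delta$. Then $\tr_{\K/\Q}(\delta H)$ is a symplectic form on $\K^{n+1}$, and a symplectic basis identifies this space with $\Q^{2r}$. We obtain an embedding
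$$\SU(n,1)\times G_c\subset\Sp(2r,\R),$$
where $G_c$ is the product of the compact groups $\SU(n+1)$ at the other places. A finite index subgroup of $\SU(H,\mathcal O_\K)$, embedded through all the places, lies in $\Sp(2r,\Z)$.

The first summand of $\R^{2r}$ is the sum of the symplectic planes $\C e_i$, and its complexification is $V\oplus\overline V$. The symplectic form has opposite signs on $\C e_0$ and on the other planes. After changing the sign of $\delta$ if needed, we can therefore choose Fock variables $w,u_1,\dots,u_n$ for these planes so that $v\in V$ acts, up to a common scalar factor, by the operator $A(v)$ given by
$$A(e_0)=\partial_w,\qquad A(e_i)=-u_i\quad(1\leq i\leq n).$$
The elementary matrices $E_{i0}:e_0\mapsto e_i$ and $E_{0i}:e_i\mapsto e_0$ belong to $\lie{sl}(V)=\lie{su}(n,1)\otimes\C$. The relation $[X,A(v)]=A(Xv)$ shows that they act by $u_iw$ and $-\partial_{u_i}\partial_w$ respectively.

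On the remaining summands we use the Fock model whose vacuum is fixed by $G_c$. Then $G_c$ acts trivially on the space $\Sch_0\subset\Sch$ of functions depending only on $w,u_1,\dots,u_n$.

For a negative vector $x=\sum_ix_ie_i$ define
$$\phi_x=\frac1{x_0}\exp\Big(\frac w{x_0}\sum_{i\geq1}x_iu_i\Big).$$
The norms of its homogeneous components decrease geometrically. So $\phi_x\in\Sch_0$, and $x\mapsto\phi_x$ is holomorphic.

\begin{lemma}\label{lemma:omega}
The embedding of $\SU(n,1)\times G_c$ lifts to $\Mp(2r,\R)$. The expression $\omega=A(dx)\phi_x$ defines a closed $\Sch_0$-valued 1-form on the ball, and $g^*\omega=g\omega$ for all $g\in\SU(n,1)$.
\end{lemma}

\begin{proof}
Direct differentiation gives
$$u_iw\,\phi_x=x_0\,\partial_{x_i}\phi_x\qquad\text{and}\qquad-\partial_{u_i}\partial_w\phi_x=x_i\,\partial_{x_0}\phi_x.$$
So the identity $X\phi_x=d\phi_x(Xx)$ holds for $X=E_{i0}$ and $X=E_{0i}$. The elements $X$ satisfying it form a Lie subalgebra, and these matrices generate $\lie{sl}(V)$. Hence $g\phi_x=\phi_{gx}$ for $g$ in the universal cover of $\SU(n,1)$.

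The kernel of this cover acts by scalars $\pm1$ and fixes $\phi_x$, so it acts trivially. As $G_c$ is simply connected, the first statement follows.

One has $A(x)\phi_x=0$, and $\phi_x$ is homogeneous of degree $-1$ in $x$. Therefore $\omega$ descends to the set of negative lines. It is equivariant because $A(gv)=gA(v)g^{-1}$. In the coordinates $z$,
$$\omega=-\exp\Big(w\sum_jz_ju_j\Big)\sum_iu_i\,dz_i,$$
and this form is closed.
\end{proof}

\subsubsection*{Non vanishing of the first cohomology}

Let $\G$ be as in Proposition~\ref{prop:theta}. By b), for $\lambda\in\Q^{2r}$ the restriction of $\Theta_\lambda$ to $\Sch_0$ is invariant under a finite index subgroup $\G_\lambda$ of $\G$. For $\phi\in\Sch_0$, let $\|\phi\|_\lambda$ be the $L^2$ norm of the function $g\mapsto\Theta_\lambda(g\phi)$ on $\G_\lambda\backslash G$.

\begin{lemma}\label{lemma:weak}
Let $Q_j=(\frac1j\Z/\Z)^{2r}$. For every $\phi\in\Sch_0$,
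$$\lim_{j\to\infty}\frac1{\#Q_j}\sum_{\lambda\in Q_j}\|\phi\|_\lambda^2=\|\phi\|^2.$$
\end{lemma}

\begin{proof}
The quantity inside the limit is the mean of the function
$$f_j(g)=\frac1{\#Q_j}\sum_{\lambda\in Q_j}|\Theta_\lambda(g\phi)|^2.$$
If an element $\g$ above $\Sp(2r,\Z)$ preserves $\Theta_0$, then $\Theta_\lambda\circ\g=\Theta_{\g^{-1}\lambda}$, and $\g$ permutes $Q_j$. So all the $f_j$ are invariant under a single finite index subgroup of $\G$.

By a), the Riemann sums $f_j(g)$ converge to $\|g\phi\|^2=\|\phi\|^2$, uniformly on compact subsets of $G$. Since that subgroup is cocompact, the convergence is uniform on $G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:theta}]
For rational $\lambda$, let $\alpha_\lambda$ be the $V^*$-valued 1-form on $\X$ whose pairing with $v\in V$ is $\Theta_\lambda(A(v)\omega)$. By Lemma~\ref{lemma:omega} it is a closed element of $\Omega^1(\G_\lambda,V^*)$. In the moving frame its coefficients are fixed linear combinations of the functions $g\mapsto\Theta_\lambda(g(u_iu_k))$. Hence
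\begin{equation}\label{eq:bound1}
\|\alpha_\lambda\|_2^2\leq C\sum_{i,k}\|u_iu_k\|_\lambda^2,
\end{equation}
where $C$ denotes a constant depending only on $G$.

Suppose that $H^1(\G_\lambda,V^*)=0$ for every rational $\lambda$. Then $\alpha_\lambda=ds_\lambda$ with $s_\lambda\in\Omega^0(\G_\lambda,V^*)$. For any 0-form $s$ and any $X\in\lie p$ one has $2\int(D_Xs,Xs)=\int D_X(s,Xs)=0$. Formula (\ref{eq:d}) then gives $\|ds\|_2^2\geq\sum_i\|X_is\|_2^2$. As $V^*$ has no non zero invariant vector, it follows that
\begin{equation}\label{eq:bound2}
\|s_\lambda\|_2^2\leq C\|\alpha_\lambda\|_2^2.
\end{equation}

For $0<\tau<1$, let $I_\tau\subset\X$ be the segment from $o$ to $(\tau,0,\dots,0)$. Let $a\in G$ be the transvection in the plane of $e_0,e_1$ that sends $o$ to the other end of $I_\tau$. It fixes $e_2$. Put
$$\psi_\tau=\int_{I_\tau}A(e_2)\omega=u_2\sum_{k\geq0}\frac{\tau^{k+1}}{(k+1)!}\,w^ku_1^{k+1}\in\Sch_0.$$
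By equivariance, $\Theta_\lambda(g\psi_\tau)$ is the integral over $gI_\tau$ of $\alpha_\lambda$ paired with the vector $ge_2=gae_2$. In the moving frame this reads
$$\Theta_\lambda(g\psi_\tau)=(s_\lambda)_{ga}(e_2)-(s_\lambda)_g(e_2).$$
Right translation by $a$ preserves the measure. So (\ref{eq:bound1}) and (\ref{eq:bound2}) yield
$$\|\psi_\tau\|_\lambda^2\leq C\sum_{i,k}\|u_iu_k\|_\lambda^2,$$
with $C$ independent of $\lambda$ and $\tau$.

Averaging over $\lambda\in Q_j$ and applying Lemma~\ref{lemma:weak}, we find that $\|\psi_\tau\|$ is bounded independently of $\tau$. But
$$\|\psi_\tau\|^2=\sum_{k\geq0}\frac{\tau^{2k+2}}{k+1}=-\log(1-\tau^2)$$
tends to infinity as $\tau\to1$. This contradiction proves the proposition.
\end{proof}

\subsubsection*{Consequences}

We can now prove Theorem A.

\begin{cor}\label{cor:complex}
Let $n\geq2$. Every cocompact arithmetic lattice of simplest type in $\SU(n,1)$ acts properly on an affine space.
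\end{cor}

\begin{proof}
After conjugation, the lattice has a torsion free subgroup of finite index contained in $\SU(H,\mathcal O_\K)$. By Proposition~\ref{prop:theta}, a further finite index subgroup satisfies the hypothesis of Theorem~\ref{thm:positive} with $E=V^*$. We conclude with Lemma~\ref{lemma:induction}.
\end{proof}

\begin{cor}\label{cor:real}
Let $n\geq4$ and $n\neq7$. Every cocompact arithmetic lattice of $\SO_0(n,1)$ acts properly on an affine space.
\end{cor}

\begin{proof}
We use the classification of these lattices (see Li--Millson~\cite{lm}). Up to conjugation, the lattice is commensurable with the integral points of $\SO(\mathcal A,\iota)$, where $\mathcal A$ is a central simple algebra of degree $n+1$ over a totally real field $\K_0$ and $\iota$ is an involution of orthogonal type. The algebra splits at all real places. At one of them $\iota$ is adjoint to a form of signature $(n,1)$, and at the others to definite forms.

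We embed this group in a unitary group, following Raghunathan--Venkataramana~\cite{rv}. The algebra $\mathcal A$ is a matrix algebra over $\K_0$ or over a quaternion algebra, so it is split by some totally imaginary quadratic extension $\K$. The tensor product of $\iota$ with the conjugation of $\K$ is then a unitary involution of $\mathcal A\otimes\K=M_{n+1}(\K)$. It is adjoint to a Hermitian form $H$ as in Definition~\ref{defi:simplest}.

The inclusion $\SO(\mathcal A,\iota)\subset\SU(H)$ is defined over $\K_0$, and at the non compact place it is the inclusion of the real matrices. Hence a torsion free finite index subgroup of the lattice satisfies the hypothesis of Proposition~\ref{prop:theta}. We conclude as before, applying Theorem~\ref{thm:positive} with $G=\SO_0(n,1)$.
\end{proof}

\begin{cor}\label{cor:classification}
A connected non compact simple Lie group with finite center has a lattice acting properly on an affine space if and only if it is locally isomorphic to $\SO(n,1)$ or to $\SU(n,1)$. In that case the lattice can be chosen cocompact.
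\end{cor}

\begin{proof}
For the other groups, Theorem~\ref{thm:starkov} shows that every affine action of a lattice has a fixed point, so it is not proper.

Conversely, we may assume $n\geq2$, since $\SU(1,1)$ is locally isomorphic to $\SO(2,1)$. Take $\K=\Q(\sqrt2,i)$ and
$$H=-\sqrt2\,|x_0|^2+|x_1|^2+\dots+|x_n|^2.$$
The cocompact lattice $\SU(H,\mathcal O_\K)$ acts properly on an affine space by Corollary~\ref{cor:complex}. So does its subgroup of real matrices, which is a cocompact lattice of $\SO(n,1)$.

Torsion free finite index subgroups of these two lattices embed as cocompact lattices in the connected adjoint groups. Their preimages in any finite cover act properly, with finite kernel, on the same affine space.
\end{proof}

\end{document}
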